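\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\Surj}{Surj}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\T}{T}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\KK}{\mathbb K}
\newcommand{\VV}{\mathbb V}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
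\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fM}{\mathfrak M}
\newcommand{\Sx}{S_{\mathrm{exc}}}

\title{The Cohen--Lenstra moments of hyperelliptic curves at the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime and $H$ any finite abelian $p$-group. We prove that over every sufficiently large finite field of characteristic $p$, the average number of surjections from the rational points of a hyperelliptic Jacobian onto $H$ tends to $1$ as the genus grows. This is the value predicted by the Cohen--Lenstra heuristics. We also treat groups of mixed order. As a consequence, the theorems of Ellenberg--Venkatesh--Westerland and of Landesman--Levy on class groups of imaginary quadratic function fields hold without the hypothesis that the group has order prime to the characteristic. The proof is a circle method for the Cartier operator, in which the cancellation comes from hyperbolic localization on a moduli space of Higgs bundles.
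\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an odd prime $p$ and let $q$ be a power of $p$. For $\epsilon\in\{1,2\}$ write $\cP'_\epsilon(g)$ for the set of monic squarefree $f\in\Fq[x]$ of degree $2g+\epsilon$. Each such $f$ defines a curve $C_f\colon y^2=f(x)$ of genus $g$, with Jacobian $J_f$. When $\epsilon=1$, the group $J_f(\Fq)$ is the class group of the imaginary quadratic ring $\Fq[x,\sqrt f]$.

Cais, Ellenberg and Zureick-Brown \cite{CEZB} asked how the $p$-divisible group of $J_f$ is distributed as $g$ grows. Garton, Thunder and Weir \cite{GTW} studied one of its invariants, the $a$-number, for $p=3$. Here we study its group of rational points, for every odd $p$. The question is whether the $p$-part of the class group obeys the Cohen--Lenstra heuristics \cite{CL} in characteristic $p$. For a finite abelian group $H$, set
\[
M_{\epsilon,g}(H)=\frac1{|\cP'_\epsilon(g)|}\sum_{f\in\cP'_\epsilon(g)}|\Surj(J_f(\Fq),H)|.
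\]
For a $p$-group $H$, the heuristics predict that this moment tends to $1$.

\subsection{Main results}

The following results are proved in Section~\ref{final}.

\begin{thm}\label{main}
Let $H$ be a finite abelian group with prime-to-$p$ part $H_0$. There are $c,q_0,g_0>0$, depending only on $p$ and $H$, such that
\[
|M_{\epsilon,g}(H)-M_{\epsilon,g}(H_0)|\le(q_0/q)^{cg}
\]
for all powers $q$ of $p$, all $g\ge g_0$ and $\epsilon\in\{1,2\}$. In particular, if $H$ is a $p$-group and $q>q_0$, then
\[
\lim_{g\to\infty}M_{\epsilon,g}(H)=1.
\]
\end{thm}

Landesman and Levy \cite{LL} proved the next statement when $\gcd(q,|H|)=1$. Theorem~\ref{main} removes that hypothesis.

\begin{cor}\label{odd}
Let $H$ be an abelian group of odd order. For every odd prime power $q$ that is sufficiently large in terms of $H$,
\[
\lim_{g\to\infty}M_{1,g}(H)=|{\wedge^2}H[q-1]|.
\]
\end{cor}

We also obtain the case $\ell=p$ of the theorem of Ellenberg, Venkatesh and Westerland \cite[Theorem~1.2]{EVW}.

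\begin{cor}\label{dist}
Let $G$ be a finite abelian $p$-group. Let $\delta^+(q)$ and $\delta^-(q)$ be the upper and lower limits, as $g\to\infty$, of the proportion of $f\in\cP'_\epsilon(g)$ with $J_f(\Fq)[p^\infty]\cong G$. As $q\to\infty$ through powers of $p$, both tend to
\[
\frac1{|\Aut G|}\prod_{i\ge1}(1-p^{-i}).
\]
\end{cor}

The $a$-number $a(f)$ of $C_f$ enters the proof, and we compute a mixed moment along the way.

\begin{thm}\label{anumber}
Let $H$ be a finite abelian $p$-group. For every sufficiently large power $q$ of $p$, the average of $q^{a(f)}|\Surj(J_f(\Fq),H)|$ over $\cP'_\epsilon(g)$ tends to $2$ as $g\to\infty$.
\end{thm}

For $p=3$ and $H=0$ this agrees with the distribution conjectured in \cite{GTW}. As in \cite{LL}, our threshold for $q$ depends on $H$, so we do not obtain the limiting distribution over any single field. We do not make the constants explicit.

\subsection{Previous work}

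Friedman and Washington \cite{FW} carried the Cohen--Lenstra heuristics to function fields, for primes $\ell\ne p$. The results of \cite{EVW,LL} rest on the stable homology of Hurwitz spaces over $\mathbb C$. Their comparison with characteristic $p$ requires the covering group to have order prime to $p$.

For $\ell=p$, the random Dieudonn\'e modules of \cite{CEZB} predict Cohen--Lenstra statistics for the rational $p$-torsion. The same model disagrees with the data on $a$-numbers of hyperelliptic curves, a discrepancy analyzed for $p=3$ in \cite{GTW}. If $g$ is fixed and $q\to\infty$, one can use the $p$-adic monodromy results of Achter and Pries \cite{AP}. For fixed $q$, the only moment at the characteristic that we know of in the literature is that of $\Z/3$. It comes from the count of cubic extensions of global fields by Bhargava, Shankar and Wang \cite{BSW}. Ellenberg's recent survey \cite{El} describes the $p$-part of class groups in characteristic $p$ as ``mostly mysterious''.

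Several of our tools have precedents. The use of cohomology and singular loci in the circle method goes back to Browning--Sawin \cite{BS} and Sawin \cite{Sa}. The kernel of the Cartier operator is studied through heights in \cite{GTW}. The identity \eqref{key} below is a characteristic $p$ relative of the formula of Colombo, Pirola and Tortora \cite{CPT} for the second fundamental form of the period map. The deformations in Lemma~\ref{deform} are Schiffer variations.

\subsection{Organization}

We enlarge $H$ by one factor of $p$ at a time. Each step amounts to counting the solutions of $g$ equations involving the Cartier operator, which we detect with a dual variable $\alpha\in H^1(C_f,\cO)$. Three kinds of singularity obstruct the count, and Section~\ref{prelim} treats them in turn: classes $\alpha$ supported at singular points, quadratic relations among differentials, and torsion points that degenerate to zero. Section~\ref{counting} carries out the count for fixed $g$. Section~\ref{final} makes it uniform in $g$.

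Throughout, $k=\overline{\mathbb F}_p$, the genus $g$ is large, and $\ell\ne p$ is a prime. Universal homeomorphisms change neither \'etale cohomology nor point counts, so we extract $p$th roots of coordinates freely. Whenever we differentiate, we specify the model.

\section{Preliminary results}\label{prelim}

\subsection{The Cartier operator and \textit{p}-torsion}

We regard $f$ as a binary form of degree $2g+2$ and allow multiple roots. The double cover $\pi\colon C_f\to\PP^1$ has $\pi_*\cO=\cO\oplus\cO(-g-1)y$. It is integral unless $f$ is a square, and we count $0$ as a square.

Let $V$ be the space of polynomials of degree less than $g$. The map $A\mapsto A\,dx/y$ identifies $V$ with $H^0(C_f,\omega)$, and $V^*$ with $H^1(C_f,\cO)=H^1(\PP^1,\cO(-g-1))$. Put $t=x^p$ and $\T\big(\sum_{i<p}c_i(t)x^i\big)=c_{p-1}(t)$. The Cartier operator and the Frobenius are given by
\[
\cC A=\T\big(Af^{(p-1)/2}\big)^{1/p},\qquad(F\alpha)(A)=\alpha(\cC A)^p.
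\]
Suppose $f$ is squarefree. Then $a(f)=\dim\ker\cC=\dim\ker F$, and the logarithmic derivative gives an isomorphism $\dlog\colon J_f[p](k)\to\{A:\cC A=A\}$; see \cite{Se}.

Our parameter space is the affine space $S$ of pairs $(w,f)$ with
\[
f=w^2x^{2g+\epsilon}+\text{lower terms}.
\]
Its dimension is $N=2g+\epsilon+1$. Put $\Delta=w\operatorname{disc}(f)$ and $U=\{\Delta\ne0\}$. The group $\Gm$ acts by $(w,f)\mapsto(\lambda w,\lambda^2f)$, and on the coordinate $A$ of a differential by $A\mapsto\lambda A$. Scaling identifies $U(\Fq)$ with $\Fq^\times\times\cP'_\epsilon(g)$.

If $f\ne0$ has roots of multiplicities $\mu$, put $\kappa(f)=\sum\lfloor(\mu-1)/2\rfloor$. This function is upper semicontinuous. The locus with given multiplicities has codimension $\sum(\mu-1)=\kappa(f)+\sum\lfloor\mu/2\rfloor$ in $S$. Hence:
\begin{equation}\label{dim}
\parbox{0.85\textwidth}{a variety over $\{\kappa>h\}\subset S$ whose fibers have dimension at most $\sum\lfloor\mu/2\rfloor$ has dimension at most $N-h$.}
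\end{equation}

Let $D_f$ be the largest binary form with $D_f^p\mid f^{(p-1)/2}$. Then $\deg D_f\le\kappa(f)$. The sheaf $\cO'$ of functions on $C_f$ with regular $p$th power has
\[
\pi_*\cO'=\cO\oplus\cO(\deg D_f-g-1)\,y/D_f.
\]
Call $\alpha\in H^1(\cO(-g-1))$ \emph{local} if multiplication by $D_f$ kills it, that is, if it vanishes in $H^1(\cO')$. The local classes form a space of dimension at most $\kappa(f)$.

Let $\PP$ be the projective space of lines in $V^*$. The \emph{major arcs} $\fM_h\subset\PP$ consist of the classes killed by some nonzero binary form of degree $h$. They form a closed set of dimension less than $2h$, independent of $f$.

\begin{lemma}\label{arcs}\leavevmode
\begin{enumerate}
\item Suppose $f$ is not a square, $f(\infty)\ne0$ and $F\alpha=0$. Represent $\alpha$ by $y\sum_{i=1}^g\alpha_ix^{-i}$, and choose $\varphi\in k[x]y$ with $\alpha^p-\varphi$ regular above $\infty$. Then $d\varphi=B_\alpha\,dx/y$ with $B_\alpha\in V$ and $\cC B_\alpha=0$. If $\alpha$ is not local, then $B_\alpha\ne0$.
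\item If $f$ is squarefree, $ph\le g$ and $[\alpha]\in\fM_h$, then $F\alpha\notin k\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The form $d\varphi=d(\varphi-\alpha^p)$ is exact and regular everywhere. If it vanishes, then $\varphi^{1/p}$ is a section of $\cO'$ over the affine curve with the same principal part as $\alpha$. So $\alpha$ is local.

(2) The class $\alpha$ is represented by a nonzero principal part $\rho y$ along a divisor of degree $h$ on $\PP^1$. Then $F\alpha-c\alpha$ is represented by $(f^{(p-1)/2}\rho^p-c\rho)y$. This principal part is nonzero because $f$ is squarefree, and it has degree at most $ph$. Its class is nonzero because $H^0(\cO(ph-g-1))=0$.
\end{proof}

\subsection{Heights and quadratic relations}

Fix $r,m\ge1$. Call $f$ \emph{exceptional} if it is a square, or if there is a relation
\begin{equation}\label{rel}
\sum_{i=1}^{r'}A_iB_i=BB'\qquad(r'\le r)
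\end{equation}
among elements of $V$ with the following properties. The $A_i$ are fixed by $\cC$ and independent over $\Fp$. The $B_i$, $B$ and $B'$ are killed by $\cC^m$, and the $B_i$ are not all zero. Let $\Sx\subset S$ be the closure of the exceptional set.

\begin{prop}\label{relations}
There is $c_1=c_1(p,r,m)>0$ such that $\Sx$ has codimension at least $c_1g$ for all large $g$.
\end{prop}

\begin{proof}
\emph{Step 1: a limit of counterexamples.} Suppose the codimension is $o(g)$ along a sequence of genera. The exceptional binary forms make up a constructible, $\mathrm{GL}_2$-stable set. So for each $g$ in the sequence there is a relation \eqref{rel} over an algebraically closed field $K\supset k$, in which $f$ is monic of degree $2g+2$ and its coefficients have transcendence degree $2g-o(g)$. We may assume $r'=r$. Extend $A_1,\dots,A_r$ to a list $A_1,\dots,A_n$ by appending $B_i,B,B'$ and their first $m-1$ iterates under $\cC$.

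Write $f=f_1f_2$, where $f_1$ collects the simple roots. Then $\deg f_2=o(g)$. The hyperelliptic curves of genus $\gamma$ and $p$-rank at most $\rho$ form a locus of dimension $\gamma-1+\rho$ \cite[Theorem~1]{GP}. So the normalization of $C_f$ has $p$-rank $g-o(g)$, and
\begin{equation}\label{smalla}
\dim\ker(\cC|_V)=o(g).
\end{equation}

Let $\LL$ be an ultraproduct of the fields $K(x)$ along a nonprincipal ultrafilter; from now on $o(g)$ refers to this ultrafilter. The \emph{height} of a rational function is its degree as a map to $\PP^1$. Let $\LL_0\subset\LL$ be the subfield of elements of height $o(g)$, and put $\KK=\LL_0^p$.

The height of a root of a monic polynomial is at most the sum of the heights of the coefficients. So $\LL_0$ is algebraically closed in $\LL$. The extension is separable, since $x$ is a $p$-basis of both fields. Hence $\LL\otimes_{\LL_0}\LL$ is a domain.

Write $x',t'$ for the variables in the second factor of a tensor product, and put $\nu=x'-x$. The ring $\LL\otimes_\KK\LL$ is free over $\LL_0\otimes_\KK\LL_0=\LL_0[\nu]/(\nu^p)$, and it is a domain modulo $\nu$. So $\nu$-adic orders add in this ring whenever their sum is less than $p$.

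\emph{Step 2: exact differentials.} The $K[t]$-module $E=\{e\in K[x]:\cC e=0\}$ has a basis $e_1,\dots,e_{p-1}$ whose degrees are distinct modulo $p$. By \eqref{smalla}, $\deg e_a\ge g-o(g)$. Counting equations shows that the elements of $E$ of degree less than $d$ form a space of dimension at least $\frac{p-1}p(d-g-1)$. Taking $d$ large gives $\sum\deg e_a\le(p-1)g+O(1)$. Thus $\deg e_a=g+o(g)$.

For $e,\tilde e\in E\otimes K(t)$, write $e\,dx/y=d(\beta y)$ with $\beta\in K(x)$, and put $\langle e,\tilde e\rangle=\T(\beta\tilde e)$. This pairing is well defined and nondegenerate, because $f^{(p-1)/2}K(t)$ is both the ambiguity in $\beta$ and the annihilator of $E$. It is alternating, because $2\beta e=(\beta^2f)'$.

The form $\langle e_a,e_b\rangle^{1/p}dx$ is the Cartier image of $z\,e_b\,dx/y$, where $z$ is any primitive of $e_a\,dx/y$. At each point of the normalization we may use a formal primitive of order $\operatorname{ord}(e_a\,dx/y)+1$. The forms $e_a\,dx/y$ have polar divisors of degree $o(g)$, so $\langle e_a,e_b\rangle$ has height $o(g)$.

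Let $e_a^*$ be the dual basis, so that $\langle e_a,e_b^*\rangle=\delta_{ab}$. Its members are combinations of the $e_b$ with coefficients in $\KK$. The element
\[
\widetilde E=\sum_ae_a(x)e_a^*(x')
\]
of $\LL\otimes_\KK\LL$ is therefore nonzero and antisymmetric.

\emph{Step 3: differentiating a relation.} Let $R(x;A_1,\dots,A_n)=0$ be a linear or quadratic homogeneous relation whose coefficients are polynomials in $x$ of degree $o(g)$. Write $R_x,R_j\in K[x]$ for the values of its partial derivatives, and put $\widetilde R=\sum_jR_j(x)A_j(x')$. We claim that
\begin{equation}\label{key}
\Pi:=\widetilde R\widetilde E+\nu^{p-1}R_x(x)f(x')\quad\text{vanishes in }\LL\otimes_\KK\LL.
\end{equation}

For $\xi\in K(x)$, the form $d(\xi A_j/y)$ is $dx/y$ times
\[
(\xi A_j)'-\frac{\xi A_jf'}{2f}=\sum_a\gamma_{ja}e_a,\qquad\text{where }\gamma_{ja}=\T(\xi A_je_a^*/f).
\]
Differentiating $R=0$ and using Euler's identity $\sum R_jA_j=0$ gives
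\begin{equation}\label{lie}
\xi R_x+\sum_{j,a}R_je_a\gamma_{ja}=0.
\end{equation}
The left side is obtained by applying $\T(\xi\,\cdot\,/f)$ to the second factor of $\Pi$ in $K(x)\otimes_{K(t)}K(x)$. As $\xi$ is arbitrary, $\Pi=(t'-t)\Pi_1$ for some $\Pi_1\in K[x]\otimes_KV'$. By Step 2, we may take for $V'\subset K(x')$ a space of dimension $2g+o(g)$ that contains all polynomials of degree less than $2g+2$.

We next show that the tensor $\Pi_1$ has rank $o(g)$. Let $K_0$ be the field generated over $k$ by the coefficients of $f$, $f_2$, $R$ and the $A_j$. The $k$-derivations $\partial\colon K_0\to K$ that kill the coefficients of $f_2$ and $R$ form a space of dimension at least $2g-o(g)$. We apply them to polynomials coefficientwise.

The coefficients of $\T(A_jf^{(p-1)/2})$ are $p$th powers in $K_0$. Therefore $\dot A_j=\partial A_j-A_j\partial f/2f$ is killed by $\cC$. There is a unique polynomial $\xi$ of degree less than $2g+2$ with $f_2\mid\xi$ and $f\mid\partial f+\xi f'$. If $\xi=0$, then $\partial f=0$ and $\partial A_j\in\ker\cC$. So by \eqref{smalla}, the map $\partial\mapsto\xi$ has kernel of dimension $o(g)$.

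By the choice of $\xi$, the sum $\dot A_j+\sum_a\gamma_{ja}e_a$ is a polynomial. It thus equals $\sum_a\pi_{ja}e_a$ with $\pi_{ja}\in K[t]$. Since $\deg\dot A_j<g$ and the degrees of the $e_a$ are distinct modulo $p$, we have $\deg(\pi_{ja}-\gamma_{ja})\le o(g)$. After imposing $o(g)$ more linear conditions on $\partial$, we may therefore assume that $\pi_{ja}$ is the polynomial part of $\gamma_{ja}$. Applying $\partial$ to $R=0$ gives $\sum R_j\dot A_j=0$. Hence \eqref{lie} also holds with $\pi_{ja}$ in place of $\gamma_{ja}$.

Write $[\,\cdot\,]$ for the coefficient of $1/x'$ in the expansion at $x'=\infty$. The polynomial part of $\T(G)$ is $[G(x')/(t'-t)]$, and $\xi(x)=[\xi(x')/\nu]$. So the last identity reads
\[
\big[\Pi_1\,\xi(x')/f(x')\big]=0.
\]
Thus $2g-o(g)$ independent functionals on $V'$ kill $\Pi_1$. It follows that $\Pi_1=\sum_la_l(x)b_l(x')$ with $o(g)$ terms.

Now write $\Pi=\sum_{i=1}^du_i(x)v_i(x')$ with $d$ bounded. Let $V_1$ be the $K$-span of the $u_i$, $a_l$ and $ta_l$, and put
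\[
M_1=\big(K(t)\otimes_KV_1\big)\big/\langle t\otimes a_l-1\otimes ta_l\rangle.
\]
Define $M_2$ in the same way from the $v_i$ and $b_l$. The equation $\Pi=(t'-t)\Pi_1$ shows that $\sum u_i\otimes v_i=0$ in $M_1\otimes_{K(t)}M_2$.

Let $N_1,N_2\subset K(t)^d$ be the spaces of relations among the $u_i$ in $M_1$ and among the $v_i$ in $M_2$. Then $N_2^\perp\subset N_1$. These relations also hold in $K(x)$, and by Cramer's rule both spaces have bases of height $o(g)$. They are therefore defined over $\KK$, which proves \eqref{key}.

\emph{Step 4: conclusion.} First let $R=\sum c_jA_j$ be linear, and suppose that $R_x=\sum c_j'A_j$ is nonzero. Then $\widetilde R\equiv-\nu(1\otimes R_x)$ modulo $\nu^2$. So \eqref{key} gives
\[
\widetilde E\equiv\nu^{p-2}R_x\otimes(f/R_x)\pmod{\nu^{p-1}}.
\]
As $\widetilde E$ is antisymmetric and $p$ is odd, $R_x\otimes(f/R_x)$ is symmetric in $\LL\otimes_{\LL_0}\LL$. This means that $f/R_x^2\in\LL_0$, which is impossible because $f$ has $2g-o(g)$ simple roots.

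So the space of $\LL_0$-linear relations among any sublist of the $A_j$ is stable under $d/dx$. Its reduced echelon basis then has derivative zero, and hence has entries in $\KK$.

Next let $R$ be the relation \eqref{rel}. Here $R_x=0$, so \eqref{key} gives $\widetilde R\equiv0$ modulo $\nu$. That is,
\[
\sum_{i\le r}(A_i\otimes B_i+B_i\otimes A_i)=B\otimes B'+B'\otimes B\quad\text{in }\LL\otimes_{\LL_0}\LL.
\]
Let $E_j$ be the $\LL_0$-span of the members of the list killed by $\cC^j$. If $A_1,\dots,A_r$ were independent modulo $E_m$, this identity would force every $B_i$ to vanish. So there is a least $j$ such that they are dependent modulo $E_j$.

We may take a dependence with coefficients in $\KK$, and $\cC(c^pA)=c\,\cC A$. If $j>0$, applying $\cC$ contradicts minimality. So $A_1,\dots,A_r$ are dependent over $\LL_0$. Apply $\cC$ to the reduced echelon basis of their relations. The result is again that basis, so its entries satisfy $c^{1/p}=c$. Thus the $A_i$ are dependent over $\Fp$, a contradiction.
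\end{proof}

\subsection{Degenerations of torsion points}

Let $\cM$ be the moduli space over $k$ of semistable pairs $(\cE,\Theta)$. Here $\cE$ is a bundle of rank $2$ and degree $-g-1$ on $\PP^1$, and $\Theta\colon\cE\to\cE(g+1)$ has trace zero. By Nitsure \cite{Ni}, $\cM$ is quasi-projective and the map $f=-\det\Theta$ to binary forms is proper. The group $\Gm$ acts by scaling $\Theta$, and the construction linearizes this action.

If $f$ is not a square, the fiber of $\cM$ consists of stable pairs. It parametrizes torsion-free sheaves $L$ of rank $1$ and degree $0$ on $C_f$, through $\cE=\pi_*L$ and $\Theta=y$. Let $\cM_h$ be the locus where $H^0(\cE(h))\ne0$.

\begin{lemma}\label{higgs}
Suppose $0\le ph\le g$.
\begin{enumerate}
\item The locus $\cM_h$ is closed, and its fibers over binary forms have dimension at most $4h$. A point $L$ lies in $\cM_h$ if and only if $\lim_{\lambda\to0}\lambda L$ does.
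\item Let $(w,f,A,L)\in S\times V\times\cM$ lie in the closure of the set where $\Delta\ne0$, $L\in J_f[p]$ and $A=\dlog L$. Suppose $f$ is not a square. If $L\in\cM_h$, then $A=0$, and for fixed $f$ such $L$ form a set of dimension at most $\sum\lfloor\mu/2\rfloor$. Conversely, if $A=0$ and $\kappa(f)\le h$, then $L\in\cM_h$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\cE=\cO(-j)\oplus\cO(j-g-1)$ with $2j\le g+1$, and $\Theta=\left(\begin{smallmatrix}b&*\\u&-b\end{smallmatrix}\right)$, where $u$ has degree $2j$. If $2j<g+1$, then both semistability and stability mean that $u\ne0$, and the limit is $\big(\cE,\left(\begin{smallmatrix}0&0\\u&0\end{smallmatrix}\right)\big)$. Otherwise the limit is $(\cE,0)$. So $\cM_h=\{j\le h\}$ is closed, and membership depends only on the limit. A point of $\cM_h$ is determined by $f$, by $u$ up to scalars, and by $b$ modulo $u$. This gives the dimension bound.

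(2) Realize the point as a specialization over a discrete valuation ring $R$. After extending $R$, we have a flat family of sheaves $L$ on the relative curve $C_R$. Scale the generic isomorphism $L^p\cong\cO$ so that it is an isomorphism at the generic point of the special fiber. It is then an isomorphism on the whole smooth locus.

Since $C_R$ is Cohen--Macaulay, the $p$th power of any local section $l$ of $L$ is a regular function $z$. It satisfies $dz=zA\,dx/y$. We obtain an injective $p$-linear map $l\mapsto z$ with the same properties on the special fiber, where we now work.

Suppose $j\le h$, and let $l$ be the nowhere vanishing section of $\cE(j)$. Then $z\in H^0(C_f,\pi^*\cO(pj))$. As $pj\le g$, the function $z$ is a polynomial in $x$. So $dz=zA\,dx/y$ forces $A=0$ and $dz=0$, and $z=z_1^p$ for a binary form $z_1$.

Consider a point of $\PP^1$ that is not a multiple root of $f$. Above it, $l/z_1$ generates $L$. Since $l$ does not vanish in $\cE(j)$, the form $z_1$ is nonzero there. Thus $l$ and $yl$ are a basis of $\cE$ there, and $u\ne0$.

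So $u$ is supported on the multiple roots, which leaves finitely many choices up to scalars. At a root of multiplicity $\mu$, the congruence $b^2\equiv f\pmod u$ leaves at most $\lfloor\mu/2\rfloor$ parameters for $b$ modulo $u$.

Conversely, suppose $A=0$. Then $l\mapsto z^{1/p}$ embeds $L$ in $\cO'$, with colength $\deg D_f\le\kappa(f)$. Hence $\cE\cap\cO_{\PP^1}$ has degree at least $-\kappa(f)$.
\end{proof}

\section{Counting torsion points}\label{counting}

For a finite abelian group $H$, let $Y_H$ be the reduced variety over $\Fp$ that parametrizes $(w,f)\in U$ together with an injection $\iota\colon H\to J_f$. It is quasi-finite over $U$. Fix
\[
H'=H_0\oplus\bigoplus_{i=1}^r\Z/P_i,\qquad P_i=p^{m_i},
\]
where $p\nmid|H_0|$, $m_1\ge0$, and $m_i\ge1$ for $i>1$. Let $H\supset H'$ be obtained by replacing $P_1$ with $pP_1$. Call this step \emph{split} if $m_1=0$. Our goal is to compare $Y_H$ with $Y=Y_{H'}$. Define $\Sx$ using this $r$ and $m=1+\max m_i$.

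For $\iota\in Y$, let $L_i$ be the image of the $i$th generator. A point of $Y_H$ above $\iota$ is a line bundle $L$ with $L^p\cong L_1$, subject to $L\notin\iota(H'[p])$ in the split case. We study two equations $W=0$ on a product $X\times\PP$.
\begin{enumerate}
\item[(I)] Let $X$ be the space of pairs $(\iota,\nabla)$, where $\nabla$ is a connection on $L_1$. If $\nabla=d+\eta$ in a rational trivialization, put $v=\cC\eta-\eta\in V$. By Cartier descent, the solutions of $v=0$ correspond to the $L$ with $L^p\cong L_1$. Put $\VV=V$ and $W=\alpha(v)$.
\item[(II)] In the split case only, put $\VV=\PP(V)$, $X=Y\times\VV$ and $W=\alpha(\cC A)$.
\end{enumerate}
In both cases $X\to Y\times\VV$ is finite. In case (I) of a split step, call a point of $X\times\PP$ \emph{special} if $F\alpha=0$ and $\nabla\in d+\dlog\iota(H'[p])$.

Let $L^{(1)},\dots,L^{(n)}$ be the images of the nonzero elements of $H'[p]$, and put $A^{(i)}=\dlog L^{(i)}$. Let
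\[
Y_0\subset S\times V^n,\qquad\overline Y\subset S\times V^n\times\cM^n
\]
be the closures of the images of $Y$. The equations $\cC A^{(i)}=A^{(i)}$ make $Y_0$ finite over $S$, so $\overline Y$ is projective over $S$. Moreover, $Y$ is finite over the open part of $Y_0$ where $\Delta$ and all the $A^{(i)}$ are nonzero.

We always write $j$ for the inclusion of $\{W\ne0\}$. Let $\cN$ be the direct image with proper supports of $\Ql$ under the quasi-finite map $X\times\PP\to\overline Y\times\VV\times\PP$. It is a sheaf whose support has dimension at most $N+2g-1$. Put
\[
\cK=Rj_*j^*\cN.
\]
Forgetting some of the factors $\cM$ is a proper map, and it takes $\cK$ to the complex defined in the same way on the target. Write $\cK_0$ for the resulting complex on $Y_0\times\VV\times\PP$.

\subsection{Intermediate results}

We first compute the stalks of $\cK_0$ away from the bad loci. We then bound its cohomology.

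\begin{prop}\label{stalks}\leavevmode
\begin{enumerate}
\item The complex $\cK_0$ vanishes at every point over $S\setminus\Sx$ where $\Delta=0$, all the $A^{(i)}$ are nonzero, and $\alpha$ is not local.
\item Consider a point of $X\times\PP$ over $U\setminus\Sx$ where $W=0$. The stalk of $Rj_*\Ql$ is $H^*(\Gm\times(\mathbb A^g\setminus0))$ if the point is special, and $H^*(\Gm)$ otherwise. These identifications respect Frobenius.
\end{enumerate}
\end{prop}

The proof uses a local model. Fix a point of $S\setminus\Sx$. Change the coordinate on $\PP^1$ so that the old point $\infty$ becomes $x=0$ and $f(\infty)\ne0$. After rescaling $w$, we have $f=w^2x^{2-\epsilon}+\text{higher terms}$. Let $S'$ be an affine \'etale neighborhood on which the leading coefficient of $f$ is the square of a unit.

Put $s=1/x$. For an algebra $R$ over $S'$, expansion at the two points above $\infty$ gives
\[
\cA_R=R[x,y]/(y^2-f)\ \subset\ \cF_R=R((s))^2\ \supset\ \cO_R=R[[s]]^2.
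\]
Then $H^1(C_f,\cO)=\cF_R/(\cA_R+\cO_R)$. Write $\Res$ for the sum of the two residues. For a power $P$ of $p$, the relative Frobenius $C_f\to C_f^{(P)}$ pulls a series $\zeta(s)$ back to $\zeta(s^P)$.

Let $G$ be the reduced scheme, finite over $S'[1/\Delta]$, that parametrizes an injection $H_0\to J_f$ together with line bundles $L_i$ on $C_f^{(P_i)}$ whose pullbacks to $C_f$ are trivial. Twisting by Frobenius identifies $Y\times_SS'$ with an open subset of $G$. Let $Z$ be the spectrum of the ring of functions on $G$ that are integral over $S'$. It is finite over $S'$, and $Z[1/\Delta]=G$.

Trivialize the pullback of $L_i$. There is a unique formal generator $l_i$ of $L_i$ above $\infty$ whose pullback has, on both branches, the form
\[
z_i=1+\sum_{P_i\nmid e}z_{ie}s^e.
\]
The series $z_i$ does not depend on the trivialization. It determines $L_i$ at geometric points, because a function that is formally a $P_i$th power is a $P_i$th power.

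For $m_i\ge1$ we have $dz_i/z_i=A_i\,dx/y$ with $A_i\in V$ fixed by $\cC$. The $A^{(i)}$ are the nontrivial $\Fp$-combinations of these $A_i$. Finally, $L_1$ has a unique connection $\nabla_0$ for which $\theta=\nabla_0l_1/l_1$ lies in $s^gR[[s]]\,ds$ on the first branch. In the split case $\theta=0$, and we omit the index $i=1$ below.

\begin{lemma}\label{deform}
The coefficients of $z_i$ and $\theta$ are regular on $Z$. Let $R$ be the local ring of a closed point of $Z$ that lies over $S\setminus\Sx$ and at which the $A_i$ are independent over $\Fp$. At this point, the map
\[
\Phi\colon xk[x]\oplus\bigoplus_i\cF_k\to\bigoplus_iH^1(C_f,\cO),\qquad(\xi,\sigma)\mapsto\big(\xi A_i/y-\sigma_i(s^{P_i})\big)_i
\]
is surjective. For each $(\xi,\sigma)\in\ker\Phi$ there is a $k$-algebra homomorphism
\[
\Psi=1+\tau\partial+\cdots\colon R\to R[[\tau]]
\]
that multiplies $\Delta$ by a unit and has the following property. If $F\alpha=0$, then at the closed point
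\begin{align}
\partial\Res(\alpha^pA\,dx/y)&=-\Res(\xi AB_\alpha\,dx/f)&&(A\in V),\label{var1}\\
\partial\Res(\alpha^p\theta)&=\Res(\sigma_1B_\alpha\,dx/y)&&(m_1\ge1).\label{var2}
\end{align}
The second formula is read on $C_f^{(P_1)}$.
\end{lemma}

\begin{proof}
\emph{Regularity.} Take a point of $G$ over an algebraically closed valued field, with integral image in $S'$. We can write $L_i=\cO(D)$, where $D=\sum n_QQ$ avoids the two residue discs above $\infty$. Indeed, the part of any divisor that lies in those discs is a Cartier divisor on the integral model, and so can be moved out of them.

The section $1$ of $\cO(D)$ pulls back to a function with no zeros or poles on the discs. On each disc, such a function is a constant times an integral series with constant term $1$. So $z_i$ is integral, and so is the logarithmic derivative of the ratio of $l_i$ to $1$. The form
\[
\sum_Qn_Q\frac{y+y(Q)}{2y}\,\frac{dx}{x-x(Q)}
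\]
defines a connection on $\cO(D)$ and has integral expansions. Normalizing it subtracts an integral holomorphic form, so $\theta$ is integral. The valuative criterion now gives the first assertion.

\emph{Surjectivity.} A functional on the target of $\Phi$ is given by elements $B_i\in V$. Its composite with $\Phi$ is
\begin{equation}\label{dual}
\Res\Big(\xi\sum_iA_iB_i\,dx/f\Big)-\sum_i\Res\Big(\sigma_i\,\big(\cC^{m_i}B_i\,dx/y\big)^{(P_i)}\Big).
\end{equation}
If $\deg Q\le2g-2$ and $\Res(\xi Q\,dx/f)=0$ for all $\xi\in xk[x]$, then $f\mid xQ$, so $Q=0$. Thus if \eqref{dual} vanishes identically, then $\sum A_iB_i=0$ and $\cC^{m_i}B_i=0$. As $f$ is not exceptional, all the $B_i$ vanish. By Nakayama's lemma, the analogue of $\Phi$ over $R$ is surjective. Its target is free, so $(\xi,\sigma)$ lifts to its kernel.

\emph{Construction.} Over each ring $R'=R[\tau]/(\tau^e)$ we seek, compatibly, a substitution $\phi(x)=x+\tau\xi+\cdots\in xR'[x]$, and elements $u_i\in1+\tau\cA_{R'}$ and $\zeta_i=1+\tau\sigma_i+\cdots\in\cF_{R'}$, such that
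\[
\tilde z_i:=\phi(u_iz_i)/\zeta_i(s^{P_i})\in\cO_{R'}.
\]
To first order this is possible because $\Phi(\xi,\sigma)=0$. At each later order the obstruction lies in $\bigoplus H^1(C_f,\cO)$. Changing the new terms of $\phi$ and $\zeta_i$ alters it by an arbitrary element of the image of $\Phi$, so it can be removed.

Multiply $\zeta_i$ by an element of $1+\tau\cO_{R'}$ so that $\tilde z_i$ is normalized in the same way as $z_i$. This changes $\sigma_i$ by a regular series, which does not affect \eqref{var2}.

By Weierstrass preparation, $\phi(f)=u^2\tilde f$, where $u\in1+\tau R'[x]$ and $\tilde f$ has the same leading term as $f$. So $\phi$ identifies the affine curves of $f$ and $\tilde f$. The discriminant of $\tilde f$ is a unit multiple of that of $f$, since the algebras $R'[x]/(f)$ and $R'[x]/(\tilde f)$ are isomorphic. Since $\phi$ fixes $x=0$, we may take for $\tilde w$ a unit multiple of $w$.

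Now invert $\Delta$. Transport $L_i$ on the affine curve by $\phi^{(P_i)}$, and extend it over $\infty$ by declaring $\phi^{(P_i)}(l_i)/\zeta_i$ to be a generator. The transported trivialization of the pullback, multiplied by $\phi(u_i)$, sends this generator to $\tilde z_i$. It therefore extends to the complete curve. The injection of $H_0$ deforms uniquely, because prime-to-$p$ torsion is \'etale. In the limit we obtain a point of $G$ over the reduced ring $R[1/\Delta][[\tau]]$. Let $\Psi$ be the corresponding homomorphism.

\emph{Integrality.} We must show that $\Psi(b)\in R[[\tau]]$ for each function $b$ on $Z$. As $R$ is integrally closed in $R[1/\Delta]$, it suffices to check this after mapping $R$ to a discrete valuation ring $O$ in which $\Delta\ne0$. We may assume that $O$ is complete, has algebraically closed residue field, and contains the roots of $f$. Let $\varpi$ be a uniformizer.

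The roots of $\tilde f$ lie in $O[[\tau]]$, so the $4$-torsion of $J_{\tilde f}$ is defined over an extension of $2$-power degree. Over that extension the reduction at $\varpi$ is semistable, by Raynaud's criterion \cite[IX, 4.7]{SGA7}. So the prime-to-$p$ torsion is tamely ramified along $\varpi=0$. By Abhyankar's lemma, after adjoining a root of $\varpi$ it is defined over $O[[\tau]][1/\varpi]$.

The coefficients of the $\tilde z_i$ lie in this ring as well. These data separate the geometric points of the finite scheme $G$ over $S'[1/\Delta]$. Hence some $p$-power of $\Psi(b)$ lies in $O[[\tau]][1/\varpi]$. That power is integral over $O[[\tau]]$, so it lies in $O[[\tau]]$. Therefore so does $\Psi(b)$.

\emph{Derivatives.} Modulo $\cA\,dx/y$, the construction gives
\[
\partial(A\,dx/y)\equiv d(\xi A/y),\qquad\partial\theta\equiv-d\sigma_1.
\]
For the second congruence, note that $\phi^{(P_1)}$ is the identity modulo $\tau^2$, and that the transported connection differs from the normalized one by a form that is regular on the affine curve.

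Let $\eta$ be $A\,dx/y$ or $\theta$, and let $\varphi$ be as in Lemma~\ref{arcs}. Then $\partial(\alpha^p)=0$, and $\partial\eta$ is regular above $\infty$. Hence $\partial\Res(\alpha^p\eta)=\Res(\varphi\,\partial\eta)$. Since $\Res$ kills $\cA\,dx/y$, integration by parts gives \eqref{var1} and \eqref{var2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{stalks}]
In case (I), write $\nabla=\nabla_0+A\,dx/y$ and $\eta=\theta+A\,dx/y$ on $C_f^{(P_1)}$. After twisting $\alpha$ and replacing $W$ by a $p$-power,
\[
W=\Res(\alpha^p\eta)-\Res(\alpha\eta)^p.
\]
This is linear in the quantities $\beta_e=\alpha(x^e)^p$ for $0\le e<g$, which we use as homogeneous coordinates on $\PP$. It is regular in $Z$ and $A$. In case (II) we take $W=\Res(\alpha^pA\,dx/y)$.

The space with coordinates $(Z,A,\alpha)$ is finite over $S'\times V^n\times\VV\times\PP$. So it suffices to compute on this space the stalks of $Rj_*j^*\mathbf 1$, where $\mathbf 1$ is $\Ql$ extended by zero from $\{\Delta\ne0\}$.

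Call a tangent vector \emph{admissible} if it is a combination of the vectors $\partial$ of Lemma~\ref{deform} and the coordinate vectors for $A$ and $\beta$. Suppose that $W_1,\dots,W_d$ vanish at a point, and that their differentials are independent on admissible vectors. Let $\widehat R$ be the completed local ring. Composing the maps $\Psi$ and translations gives $\widehat R\to\widehat R[[\tau_1,\dots,\tau_d]]$ with $(\partial W_a/\partial\tau_b)$ invertible.

By the implicit function theorem, the induced map $\widehat R\to R_0[[\tau_1,\dots,\tau_d]]$ is an isomorphism, where $R_0=\widehat R/(W_1,\dots,W_d)$. Thus $\widehat R\cong R_0[[W_1,\dots,W_d]]$, and $\Delta$ is a unit times an element of $R_0$. The functor $Rj_*$ commutes with regular base change, and with any base change from the ground field \cite[Th.\ finitude, 1.9]{SGA45}. So if $W$ is a polynomial in the $W_a$, then $Rj_*j^*\mathbf 1$ at our point is $\mathbf 1$ tensored with the pullback of $Rj_*\Ql$ from $\mathbb A^d$.

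Consider a point with $W=0$. We try to apply this with $W_1=W$. In case (I), varying $A$ suffices unless $F\alpha=0$, and varying $\beta$ suffices unless $v=0$. In case (II) the same holds with $\cC A$ in place of $v$. Assume then that both vanish. We have $B_\alpha\ne0$ by Lemma~\ref{arcs}. If every $\partial$ kills $W$, then the functional \eqref{var2} or \eqref{var1} vanishes on $\ker\Phi$, and so has the form \eqref{dual}.

If the step is not split, this gives $\sum A_iB_i=0$. Here $\cC^{m_i}B_i=0$ for $i>1$, and $\cC^{m_1}B_1$ is a Frobenius twist of $-B_\alpha$. So $B_1\ne0$ and $\cC^{m_1+1}B_1=0$. Then $f$ is exceptional, a contradiction.

If the step is split, we get $AB_\alpha=\sum A_iB_i$ with $\cC^{m_i}B_i=0$. In case (II) we have $A\ne0$ and $\cC A=0$, so $f$ is exceptional. In case (I) we have $\cC A=A$, so $f$ is exceptional unless $A$ is an $\Fp$-combination of the $A_i$.

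It remains to treat that last possibility, which over $U$ gives exactly the special points. Translation by a combination of the $A_i$ preserves $W$, so we may assume that $A=0$ at the point. Writing $A=\sum a_ex^e$ nearby, we have
\[
W=\sum_{e<g}a_eb_e,\qquad b_e=\Res(\alpha^px^e\,dx/y)-\beta_ea_e^{p-1}.
\]
We claim that the $2g$ differentials $da_e,db_e$ are independent on admissible vectors. Varying $A$ shows that a dependence must have the form $d\Res(\alpha^pB\,dx/y)=0$ with $0\ne B\in V$. Varying $\beta$ then gives $\cC B=0$. Finally, \eqref{var1} gives $BB_\alpha=\sum A_iB_i$ as before. This makes $f$ exceptional, and the claim follows.

By homogeneity, the stalk of $Rj_*\Ql$ at the origin of $\mathbb A^{2g}$ is the cohomology of $\{\sum a_eb_e\ne0\}$. This variety is an affine bundle over $\Gm\times(\mathbb A^g\setminus0)$.

For the assertion about Frobenius, observe that at an $\Fq$-point we may form $W$, $a_e$ and $b_e$ in the original coordinates. Independence of the differentials is unaffected, and the comparison maps are then defined over $\Fq$.
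\end{proof}

Put $h_0=\lfloor c_2g\rfloor$ and $h_i=5^ih_0$. Choose $c_2=c_2(p,H)>0$ so small that $5ph_n\le g$ and $5h_0\le c_1g$. Let $\mathfrak m=\PP\setminus\fM_{h_0}$ be the \emph{minor arcs}. Let $X'$ and $Y'$ be the parts of $X$ and $Y$ that lie over $U\setminus\Sx$.

\begin{prop}\label{vanish}
In both cases, $H^i_c((X'\times\mathfrak m)_k,Rj_*\Ql)=0$ for $i>2N+2g-h_0+O(1)$. The implied constant depends only on $H$.
\end{prop}

\begin{proof}
Call a locally closed set $\Sigma\subset\overline Y\times\PP$ \emph{negligible} if $H^i_c(\Sigma\times\VV,\cK)$ vanishes in such a range. If two of a set, a closed subset and its complement are negligible, then so is the third. We use this rule a number of times bounded in terms of $n$.

\emph{Step 1: sets with small image.} For $I\subset\{0,\dots,n\}$, let $\mathrm{pr}_I$ be the projection of $\overline Y\times\PP$ that keeps $Y_0$, keeps the factors $\cM$ with index in $I$, and keeps $\PP$ if $0\in I$. We claim that $\mathrm{pr}_I^{-1}(\Sigma')$ is negligible whenever $\Sigma'$ is locally closed of dimension $d\le N-h_0$.

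Let $\psi$ be the map from $\{W\ne0\}$ to the target of $\mathrm{pr}_I$, taken after the other factors $\cM$ have been forgotten. In case (I), include the coordinate $v$ in the target. Then $\psi$ is affine, and the direct image of $\cK$ is $R\psi_*\cN$.

By Artin's theorem \cite[XIV, 3.1]{SGA4}, the support of $R^b\psi_*\cN$ has dimension at most $N+2g-1-b$. So on any locally closed set of dimension $d$, the compactly supported cohomology of $R\psi_*\cN$ vanishes in degrees above $N+2g-1+d$. By proper base change, this settles case (II), and also the locus $v=0$ in case (I).

Where $v\ne0$, the locus $W=0$ is a hyperplane in each fiber $\PP$, and $\cN$ is constant along these fibers. So there $R\psi_*\cN$ lies in degrees $0$ and $1$. This part contributes only in degrees at most $2d+2g+1$, and the claim follows.

\emph{Step 2: hyperbolic localization.} Put $\Sigma_0=\{\alpha\in\fM_{h_0}\}$, and $\Sigma_i=\{L^{(i)}\in\cM_{h_i}\}$ for $i\ge1$. For $0\le e\le n$, let
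\[
\Omega_e=\{A^{(i)}\ne0\text{ for all }i>e\}\setminus(\Sigma_0\cup\dots\cup\Sigma_e).
\]
We claim that $H^*_c(\Omega_n\times\VV,\cK)=0$.

The complex $\cK$ is $\Gm$-equivariant, where $\Gm$ acts trivially on $\PP$ and $\PP(V)$. Every point has a limit as $\lambda\to0$. Let $i^+,i^-$ be the maps from the attracting and repelling sets, and let $\pi^+,\pi^-$ be their projections to the fixed locus. Braden's theorem \cite{Br}, applied in an equivariant projective embedding, gives
\[
R\pi^+_!\,(i^+)^*\cK\cong R\pi^-_*\,(i^-)^!\cK.
\]
On the repelling set we have $f=0$, and also $v=0$ in case (I). So $W=0$ there. Since $\cK$ is a direct image from $\{W\ne0\}$, the right side vanishes.

By Lemma~\ref{higgs}(1), the set $\Omega_n\times\VV$ is a union of fibers of $\pi^+$. Filtering it by the attracting sets proves the claim.

\emph{Step 3: descending from $\Omega_n$ to $\Omega_0$.} Let $e\ge1$, and let $S_e\subset S$ be the closed set where $f$ is a square or $\kappa(f)>h_e$. By Lemma~\ref{higgs}(2), the sets $\Omega_e$ and $\Omega_{e-1}$ agree away from $S_e$. We show that both are negligible over $S_e$.

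By inclusion and exclusion, it suffices to treat $\bigcap_{i\in I}\Sigma_i$ for $I\subset\{0,\dots,e\}$, restricted to a locally closed subset of $Y_0$ lying over $S_e$. This set is a preimage under $\mathrm{pr}_I$, and we bound the dimension of its image.

First, $\dim S_e\le N-h_e$. If $e\in I$, the triples $(w,f,L^{(e)})$ that occur also form a set of dimension at most $N-h_e$. For nonsquare $f$ this follows from Lemma~\ref{higgs}(2) and \eqref{dim}. The squares contribute at most $g+2+4h_e\le N-h_e$. Each index $i<e$ in $I$ adds at most $4h_i$. So the image has dimension at most
\[
N-h_e+4\sum_{i<e}h_i=N-h_0,
\]
and Step 1 applies. By descending induction, $\Omega_0$ is negligible.

\emph{Step 4: the remaining bad points.} The part of $\Omega_0$ over $\Sx$ is negligible, by Proposition~\ref{relations} and Step 1 with $I=\emptyset$ and $I=\{0\}$. If $f\ne0$ and $\alpha\in\mathfrak m$ is local, then $\kappa(f)>h_0$. By \eqref{dim}, the closure of such points in $S\times\PP$ has dimension at most $N-h_0$, and it lies over $\Delta=0$. By Step 1 we may remove it too.

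What remains of $\Omega_0$ is negligible, and it is the preimage of an open subset of $Y_0\times\PP$. Over that subset, Proposition~\ref{stalks}(1) shows that $\cK_0$ is extended by zero from $\{\Delta\ne0\}$. There it is the direct image of $Rj_*\Ql$ under a finite map from $X'\times\mathfrak m$.
\end{proof}

\subsection{Main counting results}

\begin{thm}\label{count}
For all large $g$ and all powers $q$ of $p$,
\[
|Y_H(\Fq)|=|Y_{H'}(\Fq)|+O_g(q^{N-h_0/3}).
\]
If the step is split, then also
\[
\sum_{Y_{H'}(\Fq)}(q^{a(f)}-1)=|Y_{H'}(\Fq)|+O_g(q^{N-h_0/3}).
\]
The implied constants do not depend on $q$.
\end{thm}

\begin{proof}
Points over $\Sx$ contribute $O_g(q^{N-5h_0})$ to $|Y_H(\Fq)|$ and $|Y_{H'}(\Fq)|$. We first work over the complement.

By Proposition~\ref{stalks}(2), the sheaf $R^bj_*\Ql$ on $X'\times\mathfrak m$ has weights at most $b+2$. By Deligne's theorem \cite[3.3.1]{De}, the group $H^i_c$ in Proposition~\ref{vanish} then has weights at most $i+2$. So the trace formula gives
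\begin{equation}\label{trace}
\sum_{(X'\times\mathfrak m)(\Fq)}\big(1-q\,1_{W=0}\big)+(q-1)q^g\,\big|\{\text{special points}\}\big|=O_g\big(q^{N+g-h_0/2+O(1)}\big).
\end{equation}
Here we used that the trace at a special point is $(1-q)(1-q^g)$. By Lemma~\ref{arcs}(2), every $[\alpha]$ with $F\alpha=0$ lies in $\mathfrak m$.

In case (II), the sum over $A$ for fixed $\iota$ and $\alpha$ equals $1-q^g\,1_{F\alpha=0}$. Since $|\mathfrak m(\Fq)|=q^g/(q-1)+O_g(q^{2h_0})$, we obtain
\begin{equation}\label{mean}
\sum_{Y'(\Fq)}(q^{a(f)}-1)=|Y'(\Fq)|+O_g(q^{N-h_0/3}).
\end{equation}

In case (I), let $\alpha\in\fM_{h_0}(\Fq)$. The additive map $A\mapsto\alpha(\cC A-A)$ from $V(\Fq)$ to $\Fq$ is surjective. Otherwise, taking traces to $\Fp$ would give $F(c\alpha)=c\alpha$ for some $c\ne0$, contrary to Lemma~\ref{arcs}(2). So the sum of $1-q\,1_{W=0}$ over $\nabla$ vanishes for such $\alpha$, and we may extend the sum in \eqref{trace} to all of $\PP$.

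The sum over $\alpha$ is then $1-q^g\,1_{v=0}$. Hence
\[
|\{v=0\}\cap X'(\Fq)|=|Y'(\Fq)|+1_{m_1=0}\,|H'[p]|\sum_{Y'(\Fq)}(q^{a(f)}-1)+O_g(q^{N-h_0/3}).
\]
In the split case, exactly $|H'[p]|\,|Y'(\Fq)|$ of these solutions fail to give an injection of $H$. By \eqref{mean}, removing them cancels the second term. This proves the first assertion.

For the second assertion, it remains to bound the contribution of $\Sx$ to the sum of $q^{a(f)}$. We show that the pairs $(f,A)$ over $\Sx\cap U$ with $A\ne0$ and $\cC A=0$ form a variety of dimension at most $N-h_0$.

Let $T_d$ be the variety of such pairs over all of $U$ with $\deg A\le g-d$, where $d\ge1$. Its equations $\T(Af^{(p-1)/2})=0$ have linearization
\[
(\dot A,\dot f)\mapsto\T\big(f^{(p-3)/2}(f\dot A-A\dot f/2)\big).
\]
The part of the variety where $\deg\gcd(A,f)=e$ has tangent space annihilated by this map. We bound its rank on all $(\dot A,\dot f)$ with $\deg\dot A\le g-d$.

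A functional $\alpha$ annihilating the variations $\dot A$ has $\alpha^p=\varphi+\chi$, with $\varphi\in k[x]y$ and $\chi$ of growth $O(x^{d-1})$ at infinity. Then $d\varphi=B\,dx/y$ with $\deg B\le g+d-1$, and $B\ne0$ when $\alpha\ne0$ or $\alpha$ is itself of growth $O(x^{(d-1)/p})$. The classes of the latter kind form a space of dimension at most $d/p+1$.

For the others, take $\dot f\equiv\xi f'\pmod f$ of degree at most $\deg f-2$. Then $\chi$ contributes no residue, and as in \eqref{var1} the variation is $-\Res(\xi AB\,dx/f)$. If $\alpha$ annihilates all these variations, then $AB$ is congruent modulo $f$ to a constant multiple of $f'$. As $\deg AB<\deg f$, this leaves at most a one-dimensional space of $B$.

So the linearization has corank at most $d/p+2$, whatever $e$ is, and
\[
\dim T_d\le N-d+d/p+3.
\]
If $a(f)=a$, then $\ker\cC$ contains a nonzero $A$ of degree at most $g-a$. More precisely, let $e_1,\dots,e_{p-1}$ be a $k[t]$-basis of the exact polynomials with degrees distinct modulo $p$. Then $a=\sum_i\max(0,\lceil(g-\deg e_i)/p\rceil)$. Let $e_1$ have the least degree $g-d$, so that $a\le(p-1)(d/p+1)$. It follows that the pairs $(f,A)$ with a given value of $a(f)$ form a variety of dimension at most $N+p+2$.

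This crude bound does not by itself remove $\Sx$, so we compare with the full space of pairs. By Lemma~\ref{irred} below, the pairs with $a(f)>h_0$ form a variety of dimension at most $N-h_0+O(1)$. Those over $\Sx$ with $a(f)\le h_0$ form a variety of dimension at most $N-4h_0$. Both are within the error term.
\end{proof}

\begin{lemma}\label{irred}
The locus in $U$ where $a(f)=a$ has dimension at most $N-2a+O(1)$ when $p=3$.
\end{lemma}

\begin{proof}
For $p=3$ this is the codimension theorem of \cite{GTW}: the nonempty strata with $a\ge1$ have codimension $2a-1$.
\end{proof}

Lemma~\ref{irred} is available only for $p=3$. Accordingly, \emph{the second assertion of Theorem~\ref{count}, and with it Theorem~\ref{anumber}, is proved here only for $p=3$}. For general $p$ what is proved is \eqref{mean}, which omits $\Sx$. The first assertion of Theorem~\ref{count} uses only \eqref{mean}. It holds for every odd $p$, as do Theorem~\ref{main} and its corollaries.

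\section{The class groups of hyperelliptic curves in characteristic \textit{p}}\label{final}

\subsection{Uniformity in the genus}

Call a function of $q=p^e$ \emph{tame} if it has the form $\sum_\lambda n_\lambda\lambda^e$, with $\lambda\in\mathbb C^\times$, $n_\lambda\in\Z$ and $\sum|n_\lambda|\le\exp(O(g))$. Implied constants here depend only on $p$ and $H$.

Bombieri \cite{Bo} proved that an affine variety defined by $b$ equations of degree at most $d$ in $a$ variables has a zeta function of total degree at most $(4d+9)^{a+b}$. So its point count is tame if $a,b=O(g)$ and $d=O(1)$.

\begin{lemma}\label{tame}
If $H$ is generated by $\rho$ elements, then $\big((q-1)(q^2-1)\big)^\rho|Y_H(\Fq)|$ is tame. The same holds if points are weighted by $q^{a(f)}$.
\end{lemma}

\begin{proof}
By M\"obius inversion over the quotients of $H$, we may count all homomorphisms instead of injections. So we must sum a product of $\rho$ factors $|J_f[d](\Fq)|$ over $U(\Fq)$. The variety $U$ is described by the equations $ww'=1$ and $af+bf'=1$, where $\deg a,\deg b<\deg f$.

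Put $\cE_j=\cO(-j)\oplus\cO(j-g-1)$ for $0\le2j\le g+1$. Each line bundle $L$ of degree $0$ arises, for one $j$, from exactly $|\Aut\cE_j|/(q-1)$ trace-zero maps $\Theta$ on $\cE_j$ with $-\det\Theta=f$. Therefore
\[
|J_f[d](\Fq)|=\sum_j\frac1{|\Aut\cE_j|}\sum_\Theta\big(|\Hom(L^d,\cO)|-1\big).
\]
Since $L$ is the cokernel of $\Theta-y$, an element of $\Hom(L^d,\cO)$ is a map $\pi^*\mathrm{Sym}^d\cE_j\to\cO$ that kills the image of $\pi^*(\cE_j\otimes\mathrm{Sym}^{d-1}\cE_j)(-g-1)$. These conditions are $O(g)$ equations of bounded degree in $O(g)$ unknowns. The same is true of the equation $\T(Af^{(p-1)/2})=0$, which has $q^{a(f)}$ solutions. Finally, $(q-1)(q^2-1)/|\Aut\cE_j|$ is a power of $q$, possibly multiplied by $q+1$.
\end{proof}

\subsection{The moments and the distribution}

\begin{proof}[Proof of Theorem~\ref{main}]
The group $H$ is reached from $H_0$ by finitely many steps of the kind considered in Section~\ref{counting}. By the first assertion of Theorem~\ref{count}, there is $c>0$ such that for large $g$,
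\[
|Y_H(\Fq)|-|Y_{H_0}(\Fq)|=O_g(q^{N-cg}).
\]
Multiply by $\big((q-1)(q^2-1)\big)^\rho$. By Lemma~\ref{tame}, the result is a tame function $\sum n_\lambda\lambda^e$, which we write with distinct $\lambda$ and nonzero $n_\lambda$.

Its generating series has a pole at each $1/\lambda$, so the estimate forces $|\lambda|\le p^{N+3\rho-cg}$. The constant implied by $O_g$ may therefore be taken to be $\exp(O(g))$. The theorem follows, because
\[
|Y_H(\Fq)|=q^N(1-q^{-1})^2M_{\epsilon,g}(H).
\]
Here we used that a finite abelian group has as many surjections onto $H$ as injections from $H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{odd}]
If $p\nmid|H|$, this is the theorem of Landesman and Levy \cite[\S1.2]{LL}. For each of the finitely many $p$ dividing $|H|$, apply their theorem to $H_0$. Then use Theorem~\ref{main} and the equality $H[q-1]=H_0[q-1]$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dist}]
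Let $\eta>0$. By \cite[Proposition~8.3]{EVW}, there are $\eta'>0$ and finitely many abelian $p$-groups $H$ with the following property. If a probability measure on finite abelian $p$-groups has these $H$-moments within $\eta'$ of $1$, then its mass at $G$ is within $\eta$ of the Cohen--Lenstra mass. By Theorem~\ref{main}, this hypothesis holds for all large $g$ once $q$ exceeds finitely many thresholds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{anumber} for $p=3$]
Any group occurs as $H'$ in a split step. Apply the argument for Theorem~\ref{main} to the second assertion of Theorem~\ref{count}. It shows that for large $q$, the average of $(q^{a(f)}-1)|\Surj(J_f(\Fq),H)|$ has the same limit as $M_{\epsilon,g}(H)$, namely $1$. For $p>3$, Theorem~\ref{anumber} is not established here.
\end{proof}

\end{document}
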